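\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\def\Cliff{\operatorname{Cliff}}
\def\gon{\operatorname{gon}}
\def\Pic{\operatorname{Pic}}
\def\rk{\operatorname{rk}}
\def\PP{{\mathbf P}}
\def\CC{{\mathbf C}}
\def\O{{\mathcal O}}
\def\A{{\mathcal A}}

\begin{document}

\title{On the Clifford dimension of curves in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed field of any characteristic, a smooth curve of Clifford dimension $r\geq 3$ is shown to be a projectively normal half-canonical curve of genus $4r-2$ in $\PP^r$. Thus both the Eisenbud-Lange-Martens-Schreyer conjecture and the Coppens-Martens inequality between gonality and Clifford index hold in positive characteristic.

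The same method shows that every linear series of dimension $r\geq 3$ and degree at least $4r-2$, separable or not, has a $(2r-2)$-secant $(r-2)$-plane.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $C$ be a smooth irreducible projective curve of genus $g\geq 4$ over an algebraically closed field. For a line bundle $L$ on $C$ put $\Cliff L=\deg L-2h^0(L)+2$. The {\it Clifford index} $\Cliff C$ is the minimum of $\Cliff L$ over all $L$ with $h^0(L)\geq 2$ and $h^1(L)\geq 2$, and the {\it Clifford dimension} is the least value of $h^0(L)-1$ among the bundles attaining this minimum. Most curves have Clifford dimension one, which means that $\gon C=\Cliff C+2$. The curves of Clifford dimension two are smooth plane curves. Beyond these one has the following series.

\vspace{0.3cm}

\noindent {\bf The half-canonical examples} (cf. \cite[Thm. 4.3]{elms}). For every $r\geq 3$ there are complex curves of Clifford dimension $r$, genus $4r-2$ and Clifford index $2r-3$. They are embedded in $\PP^r$ by a square root of the canonical bundle, with degree $4r-3$. For $r=3$ they are complete intersections of two cubics.

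\vspace{0.3cm}

Eisenbud, Lange, Martens and Schreyer \cite{elms} conjectured that all curves of Clifford dimension $r\geq 3$ look like these. In characteristic zero they verified this for $r\leq 9$, the case $r=3$ being due to Martens \cite{ma}. They also showed that the values of the genus and the Clifford index imply the rest of the description. The conjecture has been checked for curves on some classes of complex surfaces as well, see for instance \cite{kl}. Coppens and Martens \cite{cm} proved that $\gon C\leq \Cliff C+3$ for every complex curve.

Our purpose is to treat these questions in positive characteristic. There a linear series may be inseparable, and the uniform position principle, on which the usual genus bounds rest, can fail \cite{ra}. The argument we give uses neither hyperplane sections nor generic smoothness, so it works over every algebraically closed field.

\vspace{0.3cm}

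\noindent {\bf Theorem 1.} {\it Let $C$ be a smooth curve of Clifford dimension $r\geq 3$ over an algebraically closed field of arbitrary characteristic. Then:
\begin{itemize}
\item[(a)] the genus of $C$ is $4r-2$ and its Clifford index is $2r-3$;
\item[(b)] exactly one line bundle $L$ computes the Clifford index;
\item[(c)] $2L\sim K_C$, and $L$ embeds $C$ in $\PP^r$ as a projectively normal curve;
\item[(d)] $\gon C=2r$, the variety $W^1_{2r}(C)$ has pure dimension one, and each of its points is of the form $L-B$ with $B$ effective of degree $2r-3$.
\end{itemize}

Consequently $\gon C\leq \Cliff C+3$ for every smooth curve of genus at least four, in every characteristic.}

\vspace{0.3cm}

Behind Theorem 1 lies a problem on secant planes. A $(2r-2)$-secant $(r-2)$-plane of a linear series $(L,V)$ of type $g^r_d$ is an effective divisor $Z$ of degree $2r-2$ with $\dim V(-Z)\geq 2$. One expects finitely many of them, and Castelnuovo computed their virtual number (see \cite[Ch. VIII]{acgh} and \cite{fa}). His formula is an alternating sum, so it does not say directly whether such planes exist. Coppens and Martens \cite[Thm. A]{cm} obtained planes with one secant point less, for complete series with $d\geq 4r-7$ on complex curves. We obtain the full number of points:

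\vspace{0.3cm}

\noindent {\bf Theorem 2.} {\it On a smooth curve over an algebraically closed field of arbitrary characteristic, every $g^r_d$ with $r\geq 3$ and $d\geq 4r-2$ has a $(2r-2)$-secant $(r-2)$-plane.}

\vspace{0.3cm}

The series in Theorem 2 may be incomplete or inseparable, and it may have base points.

The plan of playing the vanishing of Castelnuovo's number against a bound for the genus comes from \cite{elms}. We add two ingredients. The first is a genus bound obtained from vector bundles on the Grassmannian of pencils in $V$. Their ranks are the second differences of the function $h^1(jL)$, and we bound these ranks from below by Chern classes, as is customary for spaces of matrices of constant rank. For $j=1$ this gives back the estimate $h^0(2L)\geq 4r-2$ of \cite{elms}. The second ingredient is a three-term recurrence for Castelnuovo's numbers, which lets us compare any curve with the half-canonical examples by Sturm's method.

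Section \ref{S:aux} contains the numerical lemmas and the genus bound. These are combined in Proposition \ref{prop:main}, from which we deduce Theorem 1 in Section \ref{S:p1} and Theorem 2 in Section \ref{S:p2}.

Throughout, curves are smooth, irreducible and projective, line bundles are written additively, and $K=K_C$.

\section{Some preparatory results}\label{S:aux}

We begin with the numbers that will occur, in two different ways, as Chern numbers. For $n\geq 1$ let
\[ P_n(z)=\sum_{j\geq 0}p_{n,j}z^j,\qquad p_{n,j}=\frac{1}{j+1}\binom{n}{j}\binom{n-1}{j}, \]
be the Narayana polynomial. For an integer $y$ define $N_j(n,y)$ by
\[ (1-z)^yP_n(z)=\sum_j N_j(n,y)z^j. \]
Thus $N_0(n,y)=1$, and $N_j(n,y)=0$ for $j<0$.

\begin{lemma}\label{lemma:rec}
Put $T=n+y+1$ and $N_j=N_j(n,y)$. Then for every integer $i$
\begin{equation}\label{eq:rec}
i(i+1)N_i+2i(T-i)N_{i-1}+(T-i)(T-i+1)N_{i-2}=n(n+1)N_{i-1}.
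\end{equation}
\end{lemma}

\begin{proof}
Both sides vanish for $i\leq 0$. If $y=0$, we have $i(i+1)N_i=(n-i+1)(n-i)N_{i-1}$ for all $i$. Using this for $i$ and for $i-1$, the left hand side becomes
\[ \big[(n-i+1)(n-i)+2i(n-i+1)+(i-1)i\big]N_{i-1}=n(n+1)N_{i-1}. \]

In general, denote the left hand side by $\Lambda_T(N)_i$, and put $N'_j=N_j(n,y+1)=N_j-N_{j-1}$. Then
\[ \Lambda_{T+1}(N')_i=\Lambda_T(N)_i-\Lambda_T(N)_{i-1}, \]
since, with $h=T-i$, both sides are equal to
\[ i(i+1)N_i+i(2h-i+1)N_{i-1}+(h+1)(h-2i+2)N_{i-2}-(h+1)(h+2)N_{i-3}. \]
Hence the lemma holds for $y$ if and only if it holds for $y+1$.
\end{proof}

\begin{lemma}\label{lemma:two}
Assume that $n\geq 2$, $y\geq 1$ and $1\leq m<n+y$. Then $N_m(n,y)$ and $N_m(n-1,y+1)$ are not both zero.
\end{lemma}

\begin{proof}
From
\[ p_{n-1,j}=\frac{(n-j)(n-j-1)}{n(n-1)}\,p_{n,j},\qquad p_{n-1,j-1}=\frac{j(j+1)}{n(n-1)}\,p_{n,j} \]
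we get $(n-1)\big(P_n-(1-z)P_{n-1}\big)=2zP_n'$. Suppose that both numbers vanish. Then the coefficient of $z^m$ in $(1-z)^yzP_n'$ is zero. Comparing the coefficients of $z^m$ in
\[ z\big((1-z)^yP_n\big)'=(1-z)^yzP_n'-yz(1-z)^{y-1}P_n \]
gives $N_{m-1}(n,y-1)=0$. As $N_m(n,y)=N_m(n,y-1)-N_{m-1}(n,y-1)$, also $N_m(n,y-1)=0$.

Now apply \eqref{eq:rec} to the sequence $N_j(n,y-1)$, for which $T=n+y>m$. The coefficient $(T-i)(T-i+1)$ is nonzero for $i\leq m$. Taking $i=m,m-1,\dots,2$ we arrive at $N_0(n,y-1)=0$, which is false.
\end{proof}

\begin{lemma}\label{lemma:sturm}
Let $s\geq r\geq 3$ and $n\geq 1$ be integers with $n(n+1)\geq (4r-6)s+2$, and let $y=r+s-n-1$. If $N_{r-1}(n,y)=0$, then $s=r$ and $n=2r-2$.
\end{lemma}

\begin{proof}
Here $T=r+s$. Put $w_i=i!\,(T-i)!\,N_{i-1}(n,y)$ for $0\leq i\leq r$, so that $w_0=w_r=0$ and $w_1>0$. Multiplying \eqref{eq:rec} by $(i-1)!\,(T-i-1)!$ we find, for $1\leq i\leq r-1$,
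\begin{equation}\label{eq:w}
w_{i+1}+2w_i+w_{i-1}=q_iw_i,\qquad q_i=\frac{n(n+1)}{i(r+s-i)}.
\end{equation}
We compare this sequence with $v_i=\binom{2r-3}{i-1}-\binom{2r-3}{i-2}$. We have $v_0=v_r=0$, and for $1\leq i\leq r-1$
\[ v_i=\frac{(2r-3)!\,(2r-2i)}{(i-1)!\,(2r-i-1)!}>0. \]
By Pascal's rule,
\[ v_{i+1}+2v_i+v_{i-1}=\binom{2r-1}{i}-\binom{2r-1}{i-1}=\frac{(2r-1)!\,(2r-2i)}{i!\,(2r-i)!}, \]
that is,
\begin{equation}\label{eq:v}
v_{i+1}+2v_i+v_{i-1}=q^0_iv_i,\qquad q^0_i=\frac{(2r-1)(2r-2)}{i(2r-i)}=\frac{(4r-6)r+2}{i(2r-i)}.
\end{equation}
Since $(4r-6)(r-i)>2$, the function $t\mapsto ((4r-6)t+2)/(t+r-i)$ is strictly increasing for $t>0$. Therefore $q_i\geq q_i^0$, and equality forces $s=r$ and $n(n+1)=(2r-2)(2r-1)$.

Let $l\geq 2$ be the first positive index with $w_l\leq 0$, so that $l\leq r$. By \eqref{eq:w} and \eqref{eq:v},
\[ \sum_{i=1}^{l-1}(q_i-q_i^0)v_iw_i=v_{l-1}w_l-v_lw_{l-1}\leq 0. \]
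All the products $v_iw_i$ in the sum are positive. Hence $q_1=q_1^0$, and the lemma follows.
\end{proof}

For a symmetric power series $\varphi(t_1,t_2)$, let $\langle\varphi\rangle_j$ be the coefficient of $t_1^jt_2^j$ minus the coefficient of $t_1^{j+1}t_2^{j-1}$. This is the coefficient of the Schur polynomial $s_{(j,j)}$ in $\varphi$. Put $\Pi=(1-t_1)(1-t_2)$. Then $\langle (t_1t_2)^i\varphi\rangle_j=\langle\varphi\rangle_{j-i}$, and for $a\geq 2$ and $j\geq 0$
\begin{equation}\label{eq:schur}
\langle \Pi^{-a}\rangle_j=\binom{a+j-1}{j}^2-\binom{a+j}{j+1}\binom{a+j-2}{j-1}=p_{a+j-1,j}.
\end{equation}

The next lemma is Castelnuovo's formula. We include the computation in order to have it in the form that we need.

\begin{lemma}\label{lemma:cast}
Let $(L,V)$ be a $g^r_d$ on a curve $C$ of genus $g$, with $r\geq 2$ and $n:=d-2r+1\geq 1$. If it has no $(2r-2)$-secant $(r-2)$-plane, then $N_{r-1}(n,g-2n-1)=0$.
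\end{lemma}

\begin{proof}
Let $E$ be the tautological bundle on the symmetric product $C_{2r-2}$, with fibre $H^0(L|_Z)$ at $Z$. By assumption the evaluation map $V\otimes\O\to E$ nowhere has rank $\leq r-1$. Porteous' formula \cite[Thm. 14.4]{fu} gives
\[ \nu:=\int \big(c_{r-1}(E)^2-c_r(E)c_{r-2}(E)\big)=0. \]

Over $\CC$ the Chern polynomial of $E$ is given by \cite[Ch. VIII, \S 2]{acgh} as
\[ c_t(E)=(1-\xi t)^{g-n-2}\exp\Big(\frac{\theta t}{1-\xi t}\Big), \]
where $\xi$ and $\theta$ are divisor classes with $\int\xi^{2r-2-i}\theta^i=g(g-1)\cdots(g-i+1)$. Integration thus amounts to replacing $\xi$ by $1$ and $\exp(\theta u)$ by $(1+u)^g$. Hence, for $i+j=2r-2$, the number $\int c_i(E)c_j(E)$ is the coefficient of $t_1^it_2^j$ in
\[ \Pi^{g-n-2}\Big(1+\frac{t_1}{1-t_1}+\frac{t_2}{1-t_2}\Big)^g=(1-t_1t_2)^g\,\Pi^{-n-2}. \]
These Chern numbers are the same in positive characteristic. Indeed $C$ lifts to a smooth projective curve over the Witt vectors \cite[Exp. III, \S 7]{sga}, the bundle $L$ lifts because points do, and Chern numbers are constant in smooth projective families. The space $V$ need not be lifted.

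By \eqref{eq:schur}, the number $\nu$ is therefore the coefficient of $z^{r-1}$ in the series $(1-z)^g\sum_jp_{n+j+1,j}z^j$. Euler's transformation of the hypergeometric series gives
\begin{align*}
\sum_jp_{n+j+1,j}z^j&={}_2F_1(n+1,n+2;2;z)\\
&=(1-z)^{-2n-1}\,{}_2F_1(1-n,-n;2;z)=(1-z)^{-2n-1}P_n(z).
\end{align*}
So $\nu=N_{r-1}(n,g-2n-1)$.
\end{proof}

We turn to the genus bound. For a linear series $(L,V)$ and an effective divisor $Z$, let $\rho_V(Z)=\dim V-\dim V(-Z)$. We call a series of dimension $r\geq 2$ {\it sparse} if
\begin{equation}\label{eq:sparse}
\deg Z<2\rho_V(Z)\quad\mbox{for every } Z>0 \mbox{ with } \dim V(-Z)\geq 2.
\end{equation}
Taking $Z$ of degree one and two, we see that a sparse series embeds $C$. It has no $(2r-2)$-secant $(r-2)$-plane, because $\rho_V(Z)\leq r-1$ in \eqref{eq:sparse}.

The following duality argument is familiar from the theory of associated sets of points, cf. \cite{ep}. The divisor $B$ is allowed to be nonreduced.

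\begin{lemma}\label{lemma:indep}
Let $(L_1,V_1)$ and $(L_2,V_2)$ be linear series, and let $B$ be an effective divisor such that $\rho_{V_1}(Z)+\rho_{V_2}(Z)>\deg Z$ whenever $0<Z\leq B$. Then the map $V_1\otimes V_2\to H^0((L_1+L_2)|_B)$ is surjective.

In particular, if $(L,V)$ is sparse and $\dim V(-B)\geq 2$, then $V^{\otimes j}\to H^0(jL|_B)$ is surjective for all $j\geq 2$.
\end{lemma}

\begin{proof}
Trivialize $L_1$ and $L_2$ near $B$. Suppose that a nonzero linear form $\lambda$ on $\O_B$ vanishes on the image, and let $Z\leq B$ be minimal such that $\lambda$ factors through $\O_Z$. Then $Z>0$, and the kernel of $\lambda$ contains no nonzero ideal of $\O_Z$. So the pairing $(f,f')\mapsto\lambda(ff')$ on $\O_Z$ is perfect. The images of $V_1$ and $V_2$ are orthogonal, whence $\rho_{V_1}(Z)+\rho_{V_2}(Z)\leq\deg Z$, contrary to the hypothesis.

The last assertion follows for $j=2$ from \eqref{eq:sparse}. For larger $j$ multiply by powers of a section in $V$ that has no zero on $B$.
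\end{proof}

We shall use the base point free pencil trick in the following form. If $W\subset H^0(L)$ is a two-dimensional subspace with base divisor $B$, then for every line bundle $M$ there is an exact sequence
\begin{equation}\label{eq:trick}
0\longrightarrow \O_C(M-L+B)\longrightarrow W\otimes \O_C(M)\longrightarrow \O_C(M+L-B)\longrightarrow 0.
\end{equation}

\begin{prop}\label{prop:diff}
Let $(L,V)$ be a sparse $g^r_d$ with $r\geq 3$. If $j\geq 1$ and $h^1(jL)\geq 2$, then
\[ h^1((j-1)L)-2h^1(jL)+h^1((j+1)L)\geq 2r-3. \]
\end{prop}

\begin{proof}
Put $M=K-jL$, $x=h^0(M)\geq 2$ and $y=h^0(M-L)$. Let $G$ be the Grassmannian of two-dimensional subspaces of $V$, which has dimension $2r-2$, and let $S$ be its tautological subbundle. Consider the Koszul complex
\begin{equation}\label{eq:kos}
0\longrightarrow \det S\otimes H^0(M-L)\longrightarrow S\otimes H^0(M)\longrightarrow \O_G\otimes H^0(M+L).
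\end{equation}
We claim that it is exact on the fibre over every point $W\in G$. The first map is clearly injective there. By \eqref{eq:trick} the kernel of the second is $H^0(M-L+B)$, where $B$ is the base divisor of $W$. By Lemma \ref{lemma:indep}, the divisor $B$ imposes independent conditions on $(j+1)L=K-(M-L)$. Riemann-Roch then gives $h^0(M-L+B)=h^0(M-L)$, which proves the claim.

The cokernel $Q$ of the last map in \eqref{eq:kos} is therefore a vector bundle, and we have to show that $\rk Q\geq 2r-3$. If $t_1,t_2$ are the Chern roots of $S^*$, then
\[ c(Q)=(1-t_1-t_2)^y\,\Pi^{-x},\qquad \int_G\varphi(t_1,t_2)=\langle\varphi\rangle_{r-1}. \]
Write $1-t_1-t_2=\Pi-t_1t_2$ and use \eqref{eq:schur}. For $0\leq u\leq x-2$ we obtain
\begin{equation}\label{eq:int}
\begin{split}
\int_G(1-t_1-t_2)^u\,\Pi^{-x}&=\sum_{i=0}^{r-1}(-1)^i\binom{u}{i}\big\langle\Pi^{-(x-u+i)}\big\rangle_{r-1-i}\\
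&=\sum_{i=0}^{r-1}(-1)^i\binom{u}{i}p_{x-u+r-2,\,r-1-i}\\
&=N_{r-1}(x-u+r-2,u).
\end{split}
\end{equation}

If $y=0$, this gives $\int c_{2r-2}(Q)=p_{x+r-2,r-1}>0$, so that $\rk Q\geq 2r-2$.

Let $y\geq 1$. Counting orders of vanishing at a point shows that the space $V\cdot H^0(M-L)$ has dimension at least $y+r$, so $x\geq y+3$. Suppose that $\rk Q\leq 2r-4$. Then neither $c(Q)$ nor $(1-t_1-t_2)c(Q)$ has a component of degree $2r-2$. Put $n=x-y+r-2$. By \eqref{eq:int} with $u=y$ and $u=y+1$,
\[ N_{r-1}(n,y)=N_{r-1}(n-1,y+1)=0. \]
As $n\geq 2$ and $n+y=x+r-2>r-1$, this contradicts Lemma \ref{lemma:two}.
\end{proof}

\begin{prop}\label{prop:genus}
Let $(L,V)$ be a sparse $g^r_d$ on a curve of genus $g$, with $r\geq 3$ and $h^1(L)\geq 2$. Then
\[ (2r-3)(2g-2)\leq d(d-3). \]
\end{prop}

\begin{proof}
Put $b=2r-3$ and $\psi(j)=h^1(jL)$, and let $l\geq 2$ be the least positive integer with $\psi(l)\leq 1$. We have $\psi(0)=g$ and $\psi(1)-\psi(0)\geq r-d$. Proposition \ref{prop:diff} applies for $1\leq j\leq l-1$, and summing twice gives
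\[ \psi(l)\geq g-l(d-r)+b\binom{l}{2}. \]
Equivalently,
\begin{equation}\label{eq:sum}
2g-2\leq l(2d-3-bl)+2(\psi(l)-1).
\end{equation}
After multiplication by $b$ this reads
\[ b(2g-2)\leq d(d-3)-(bl-d)(bl-d+3)+2b(\psi(l)-1). \]
The product $(bl-d)(bl-d+3)$ is at least $-2$, so we are done if $\psi(l)=0$. If $\psi(l)=1$, then $K-lL$ is effective and $ld\leq 2g-2$. Now \eqref{eq:sum} yields $bl\leq d-3$, so the product is nonnegative and we are done again.
\end{proof}

Both theorems will follow from the next statement.

\begin{prop}\label{prop:main}
Let $(L,V)$ be a sparse $g^r_d$ on a curve of genus $g$, with $r\geq 3$. Then $d\leq 4r-3$. If moreover $d\leq g-1$, then $d=4r-3$, $g=4r-2$ and $2L\sim K$.
\end{prop}

\begin{proof}
Put $n=d-2r+1$, $s=g-d+r-1$ and $b=2r-3$. Note that $g-2n-1=r+s-n-1$.

Assume first that $d\leq g-1$, that is, $s\geq r$. Then $h^1(L)\geq s+1\geq 2$, and $n\geq 1$ by Clifford's theorem. Since $2g-2=2s+2d-b-3$, Proposition \ref{prop:genus} gives
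\[ 2bs\leq d(d-3)-b(2d-b-3)=(d-b)(d-b-3)=n(n+1)-2. \]
By Lemma \ref{lemma:cast} we have $N_{r-1}(n,r+s-n-1)=0$. Lemma \ref{lemma:sturm} now gives $s=r$ and $n=2r-2$, which means $d=4r-3$ and $g=4r-2$. Proposition \ref{prop:diff} with $j=1$ yields
\[ h^1(2L)\geq 2r-3+2(r+1)-g=1. \]
As $\deg 2L=2g-2$, it follows that $2L\sim K$.

It remains to exclude the case where $d\geq g$ and $d\geq 4r-2$. In this case $n\geq 1$ and $g-2n-1\leq 4r-3-d<0$. All coefficients of the power series $(1-z)^{g-2n-1}P_n(z)$ are then positive, which contradicts Lemma \ref{lemma:cast}.
\end{proof}

\section{Proof of Theorem 1}\label{S:p1}

We start from the observation, made in \cite{elms}, that a series of minimal dimension computing the Clifford index has few secant planes.

\begin{lemma}\label{lemma:min}
Let $C$ have Clifford dimension $r\geq 2$, and let $L$ compute the Clifford index, with $h^0(L)=r+1$. Then $\deg L\leq g-1$ and the complete series $|L|$ is sparse.
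\end{lemma}

\begin{proof}
The bundle $K-L$ also computes the Clifford index. Hence $h^1(L)\geq h^0(L)$, that is, $\deg L\leq g-1$.

Let $Z>0$ satisfy $h^0(L-Z)\geq 2$, and put $\rho=h^0(L)-h^0(L-Z)$. As $h^1(L-Z)\geq h^1(L)\geq 2$, we have
\[ \Cliff C\leq \Cliff (L-Z)=\Cliff C-\deg Z+2\rho. \]
If equality held, then $\rho>0$, and $L-Z$ would compute the Clifford index with fewer sections than $L$. So $\deg Z<2\rho$.
\end{proof}

Now let $r\geq 3$, let $L$ be as in the lemma and put $V=H^0(L)$. By Proposition \ref{prop:main} we have $\deg L=4r-3$ and $g=4r-2$. Hence $\Cliff C=2r-3$, and (a) is proved.

Let $M$ be any line bundle computing the Clifford index. Both $h^0(M)$ and $h^1(M)$ are at least $r+1$, and their sum is $g+1-\Cliff C=2r+2$. So $h^0(M)=r+1$, and Lemma \ref{lemma:min} and Proposition \ref{prop:main} apply to $M$. They give
\begin{equation}\label{eq:M}
\deg M=4r-3,\qquad 2M\sim K,\qquad |M| \mbox{ is sparse.}
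\end{equation}

\begin{lemma}\label{lemma:pencil}
We have $\gon C=2r$. Every $A\in W^1_{2r}(C)$ is base point free with $h^0(A)=2$, and $h^0(M-A)=1$ for every $M$ computing the Clifford index.
\end{lemma}

\begin{proof}
In any characteristic $W^1_k(C)$ is nonempty when $2k\geq g+2$, by \cite{kla}. So $W^1_{2r}(C)\neq\emptyset$. A line bundle $A$ with $h^0(A)\geq 2$ and $\deg A\leq 2r$ has $h^1(A)\geq 2$, and by \eqref{eq:M} it does not compute the Clifford index. Hence $\Cliff A\geq 2r-2$, which forces $\deg A=2r$ and $h^0(A)=2$. In particular $\gon C=2r$ and $A$ has no base points.

The pencil trick gives $h^0(M+A)+h^0(M-A)\geq 2r+2$. Since $2M\sim K$, Riemann-Roch gives $h^0(M+A)-h^0(M-A)=2r$. So $h^0(M-A)\geq 1$, and equality holds because $\deg (M-A)=2r-3<\gon C$.
\end{proof}

Fix $A\in W^1_{2r}(C)$. Let $B$ be the divisor in $|L-A|$, of degree $2r-3$, and put $W=V(-B)$.

To prove (b), let $M$ compute the Clifford index and let $0<Z\leq B$. Then $2\rho_V(Z)>\deg Z$. We also have $2\rho_{H^0(M)}(Z)>\deg Z$: this follows from \eqref{eq:M} if $h^0(M-Z)\geq 2$, and otherwise $\rho_{H^0(M)}(Z)\geq r$. By Lemma \ref{lemma:indep}, the divisor $B$ imposes independent conditions on $L+M\sim K-(M-L)$. Therefore
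\[ h^0(M-L)=h^0(M-L+B)=h^0(M-A)=1, \]
and $M\sim L$, as the degrees are equal.

For (c), we already know that $2L\sim K$ and that $L$ is very ample. It remains to show that $V\otimes H^0(jL)\to H^0((j+1)L)$ is surjective for $j\geq 1$. By Lemma \ref{lemma:indep} the image surjects onto $H^0((j+1)L|_B)$. So it suffices to check that
\[ W\otimes H^0(jL)\longrightarrow H^0((j+1)L-B)=H^0(jL+A) \]
is surjective, for which we use \eqref{eq:trick}.
\begin{itemize}
\item For $j=1$ the image has dimension $2(r+1)-1=h^0(L+A)$.
\item For $j=2$ it has dimension $2g-h^0(K-A)=6r-3=h^0(K+A)$.
\item For $j\geq 3$ the cokernel embeds in $H^1((j-1)L+B)$, which vanishes because the degree exceeds $2g-2$.
\end{itemize}

For (d), only the dimension of $W^1_{2r}(C)$ is left to determine. By Lemma \ref{lemma:pencil}, the map $B'\mapsto L-B'$ is a bijective morphism onto $W^1_{2r}(C)$ from the locus
\[ \{B'\in C_{2r-3}\;|\;\rho_V(B')\leq r-1\}. \]
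This is a determinantal locus of codimension at most $2(r-2)$ at each of its points. So all components of $W^1_{2r}(C)$ have dimension at least one.

Suppose that $W^1_{2r}(C)$ contains an integral projective surface $Y$. Let $\A$ be the Poincar\'e bundle on $C\times \Pic^{2r}C$, normalized at a point $p\in C$. Let $\eta$ be the class of $\{p\}\times\Pic^{2r}C$, and $\theta$ the pullback of the theta class. By \cite[Ch. VIII, \S 2]{acgh},
\[ c_1(\A)=2r\eta+\gamma,\qquad \eta^2=\eta\gamma=0,\qquad \gamma^2=-2\eta\theta, \]
where $\gamma$ has degree zero on the fibres isomorphic to $C$. In positive characteristic these relations hold in $\ell$-adic cohomology, as one sees by lifting $(C,p)$ as in Lemma \ref{lemma:cast}.

By Lemma \ref{lemma:pencil}, the direct image of $\A|_{C\times Y}$ is a vector bundle $F$ of rank two on $Y$, and its pullback surjects onto $\A|_{C\times Y}$. Hence, on $C\times Y$,
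\[ 0=c_2(F^*\otimes\A)=-2\eta\theta+(2r\eta+\gamma)c_1(F^*)+c_2(F^*). \]
Intersecting with $\gamma$ gives $\int_Y\theta\, c_1(F^*)=0$. Intersecting with $\theta$ then gives $\int_Y\theta^2=0$, which contradicts the ampleness of the theta divisor. This proves (d).

Finally, let $C$ be any curve of genus at least four, and let $r$ be its Clifford dimension. If $r=1$, then $C$ has a pencil of degree $\Cliff C+2$. If $r=2$, then $C$ is a smooth plane curve of degree $\Cliff C+4$ by Lemma \ref{lemma:min}, and projection from one of its points has degree $\Cliff C+3$. If $r\geq 3$, then $\gon C=\Cliff C+3$ by (a) and (d). This completes the proof of Theorem 1.

\section{Proof of Theorem 2}\label{S:p2}

Let $(L,V)$ be a $g^r_d$ with $r\geq 3$ and $d\geq 4r-2$. We argue by induction on $r$.

By Proposition \ref{prop:main} the series is not sparse. So there is a divisor $Z_0>0$ with $\rho_V(Z_0)\leq r-1$ and $\deg Z_0\geq 2\rho_V(Z_0)$. From it we obtain an integer $k$ and an effective divisor $Z$ such that
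\[ 1\leq k\leq r-1,\qquad \deg Z=2k,\qquad \rho_V(Z)\leq k. \]
Indeed, if $\rho_V(Z_0)>0$, take $k=\rho_V(Z_0)$ and any $Z\leq Z_0$ of degree $2k$. If $\rho_V(Z_0)=0$, take $k=1$ and $Z=2p$ for a point $p$ of $Z_0$.

Choose a subspace $V'\subset V(-Z)$ of dimension $r-k+1$. Then $(L-Z,V')$ is a $g^{r-k}_{d-2k}$. It suffices to find an effective divisor $Z'$ of degree $2(r-k)-2$ with $\dim V'(-Z')\geq 2$, for then $Z+Z'$ is the required secant divisor.

If $r-k=1$, take $Z'=0$. If $r-k\geq 3$, then $Z'$ exists by induction, as $d-2k\geq 4(r-k)-2$.

Suppose that $r-k=2$ and that there is no such $Z'$. Then $V'$ separates all divisors of degree two, so it embeds $C$ as a smooth plane curve of degree $\delta=d-2r+4\geq 2r+2$. Its hyperplane bundle $H=L-Z$ satisfies $h^0(H)=3$ and $K-H\sim(\delta-4)H$. Any subscheme of $\PP^2$ of length at most $\delta-3$ imposes independent conditions on forms of degree $\delta-4$, and $\deg Z=2r-4\leq\delta-6$. By Riemann-Roch,
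\[ h^0(L)=h^0(H+Z)=h^0(H)=3. \]
This is impossible, since $h^0(L)\geq r+1\geq 4$, and Theorem 2 follows.

\begin{rem}
{\rm Smooth plane curves show that the hypothesis $r\geq 3$ is needed in Theorem 2. The bound on $d$ cannot be lowered to $4r-3$. Over $\CC$ this is shown for every $r$ by the half-canonical examples, together with Lemma \ref{lemma:min}. In any characteristic it is shown for $r=3$ by a smooth complete intersection of two cubic surfaces, which has no $4$-secant line.}
\end{rem}

\end{document}
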